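\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}

\title{Minkowski's inequality for polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a convex polyhedron have $f$ faces, $e$ edges and $v$ vertices, and put $p=2e/f$ and $q=2e/v$. We prove that its surface area $S$ and its edge curvature $M$, which is $2\pi$ times the mean width, satisfy
\[
 M^2\ge 2e\,\tan\frac\pi p\,\arccos^2\Bigl(\frac{\cos(\pi/q)}{\sin(\pi/p)}\Bigr)\,S .
\]
The five Platonic solids are the only equality cases. At given area, the icosahedron therefore has the least mean width among polyhedra with at most twelve vertices, and the dodecahedron among those with at most twelve faces or at most thirty edges. The inequality implies the lower bound for the edge curvature in terms of the inradius conjectured by L.~Fejes T\'oth. It also shows that the cube, the octahedron and the dodecahedron minimize mean width at given volume in their classes. We divide the edge curvature among weighted vertex cells in prescribed proportions and compare each cell with a regular cone. The value of the regular cell is a strictly convex function of two angles.
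\end{abstract}

\section{Introduction}

Minkowski's inequality $M^2\ge4\pi S$ says that the ball has the least mean width among convex bodies in $\mathbb R^3$ of given surface area \cite{minkowski}. As with the isoperimetric inequality, one expects the regular solids to take the place of the ball once the numbers of faces and vertices are bounded. For surface area and volume this question goes back to Steiner \cite{steiner}, and L.~Fejes T\'oth answered it for the cube and the dodecahedron \cite{ft48}. He also bounded the volume and the area of a polyhedron in terms of its inradius, with equality for all five regular solids, and conjectured the corresponding bound for the edge curvature; see \cite{ft50}, \cite[Ch.~5]{lagerungen} and the survey \cite{florian}. We prove the polyhedral form of Minkowski's inequality and deduce this conjecture from it.

A \emph{polyhedron} is a convex polytope $P\subset\mathbb R^3$ with nonempty interior. Write $f,e,v$ for its numbers of faces, edges and vertices, and $S$ for its surface area. For an edge $E$, let $\ell_E$ be its length and $\phi_E$ the angle between the outer normals of its two faces. The edge curvature
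\[
 M=\frac12\sum_E\ell_E\phi_E
\]
equals $2\pi$ times the mean width, and $M^2/S$ depends only on the shape of $P$. The numbers $p=2e/f$ and $q=2e/v$ are the mean number of sides of a face and the mean degree of a vertex.

\begin{theorem}\label{thm:main}
Every polyhedron satisfies
\begin{equation}\label{eq:main}
 \frac{M^2}{S}\ge 2e\,\tan\frac\pi p\,\arccos^2\Bigl(\frac{\cos(\pi/q)}{\sin(\pi/p)}\Bigr).
\end{equation}
Equality holds if and only if the polyhedron is a Platonic solid.
\end{theorem}

\paragraph{Bounding a single count.}
For real $f,v>2$, let $B(f,v)$ denote the right side of \eqref{eq:main} with $e=f+v-2$.

\begin{corollary}\label{cor:counts}
A polyhedron with at most $n$ vertices, at most $n$ faces, or at most $n$ edges satisfies, respectively,
\[
 \frac{M^2}S\ge B(2n-4,n),\qquad
 \frac{M^2}S\ge B(n,2n-4),\qquad
 \frac{M^2}S\ge B\Bigl(\frac n3+2,\frac{2n}3\Bigr).
\]
The equality cases are exactly those in the following table.
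\begin{center}\upshape
\begin{tabular}{@{}llc@{}}
\toprule
Solid & Unique minimizing shape among polyhedra with at most & $M^2/S$\\
\midrule
Tetrahedron & $4$ vertices, or $4$ faces, or $6$ edges & $18.97$\\
Octahedron & $6$ vertices & $15.75$\\
Cube & $6$ faces, or $12$ edges & $14.80$\\
Icosahedron & $12$ vertices & $13.83$\\
Dodecahedron & $12$ faces, or $30$ edges & $13.36$\\
\bottomrule
\end{tabular}
\end{center}
\end{corollary}

The last column is rounded; the ball has $4\pi\approx12.57$.

\paragraph{Inradius and volume.}
The next statement is Fejes T\'oth's conjecture. It needs no hypothesis on the position of the ball.

\begin{corollary}\label{cor:inradius}
If a polyhedron contains a ball of radius $r$, then
\[
 M\ge 2e\,\sin\frac\pi p\,
 \Bigl(\tan^2\frac\pi p\,\tan^2\frac\pi q-1\Bigr)^{1/2}
 \arccos\Bigl(\frac{\cos(\pi/q)}{\sin(\pi/p)}\Bigr)\,r .
\]
Equality holds only for a Platonic solid and its inscribed ball.
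\end{corollary}

\begin{corollary}\label{cor:volume}
At given volume, the cube uniquely minimizes the mean width among polyhedra with at most six faces. The same is true of the regular dodecahedron among polyhedra with at most twelve faces, and of the regular octahedron among polyhedra with at most six vertices.
\end{corollary}

Corollary~\ref{cor:volume} is limited to classes for which we can quote a published isoperimetric inequality. We do not identify the minimizers of $M^2/S$ for counts that are absent from the table, and we do not treat higher dimensions.

\paragraph{The three ingredients.}
Cut a Platonic solid by the perpendicular bisecting planes of its edges. This leaves one cell at each vertex, and the cells carry equal shares of $M$ and of $S$. We move the cutting planes so that a comparable division is available for every polyhedron.

\emph{A cell comparison.} A cell is described by the distances from its vertex to the planes that cut the incident edges. Its share $M_i$ of the edge curvature is linear in these distances, and its share $S_i$ of the area is quadratic. They satisfy $M_i^2\ge a(N_i)S_i$, where $a(N_i)$ depends only on the spherical polygon $N_i$ of outer normals at the vertex. Lemma~\ref{lem:cell} shows that the regular polygon minimizes $a$ when the area and the number of sides are given.

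\emph{A partition.} The cell inequalities cannot be added for arbitrary cuts, because Cauchy--Schwarz points the wrong way. They can be added when $M_i$ is proportional to $a(N_i)$. Lemma~\ref{lem:weights} achieves this with one weight for each vertex. The cuts may then fall outside their edges and the cells may overlap, but Lemma~\ref{lem:faces} shows that $S\le\sum S_i$ in all cases. Thus $M^2\ge S\sum a(N_i)$.

\emph{Angular convexity.} The value of a regular cell is a multiple of the profile
\begin{equation}\label{eq:profile}
 U(\alpha,\beta)=\delta^2\tan\alpha,\qquad
 \cos\delta=\frac{\cos\beta}{\sin\alpha},\qquad 0<\delta\le\frac\pi2 .
\end{equation}
It is positive and continuous on the triangle
\[
 \Delta=\{(\alpha,\beta):0<\alpha<\pi/2,\ \pi/2-\alpha<\beta\le\pi/2\}.
\]
The right side of \eqref{eq:main} is $2e\,U(\pi/p,\pi/q)$. Let $H$ be the closed segment from $(\pi/2,0)$ to $(0,\pi/2)$.

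\begin{theoremA}
The Hessian of $U$ is positive definite in the interior of $\Delta$. If $z\in\Delta$, $z_0\in H$, and the open segment between them lies in the interior of $\Delta$, then
\begin{equation}\label{eq:shrink}
 U\bigl(\tau z+(1-\tau)z_0\bigr)<\tau\,U(z)\qquad(0<\tau<1).
\end{equation}
\end{theoremA}

\subsection{Relation to earlier work}

The plan of the proof is taken from Wang's solution of the P\'olya--Szeg\H{o} conjectures for polygons \cite{wang}. He chooses weights that tie the opening of each cell to its share of the polygon, compares each cell with an isosceles triangle, and sums by convexity of a profile. The weighted side cells in that argument are due to Bogosel, Bucur and Fragal\`a \cite{bbf}, and Li's proof of the eigenvalue inequality also uses convex cells \cite{li}. Our cells belong to vertices instead of sides, and their openings are fixed by the polyhedron. The weights are therefore used to adjust their sizes. The conformal rearrangement of \cite{wang} is replaced by a Lagrange multiplier argument on the sphere. We use no theorem from these three papers.

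Applying Jensen's inequality to a function of two angles, so that $f$, $e$ and $v$ all enter, is Fejes T\'oth's device \cite{ft50,lagerungen}. His proofs decompose the polyhedron from one interior point. Partial results on his edge curvature conjecture prescribe only the number of faces or restrict the position of that point; see \cite{florian}. To our knowledge the general case was open, and we know of no earlier proof of \eqref{eq:main}. B\"or\"oczky and B\"or\"oczky~Jr.\ treated isoperimetric problems for polytopes with few vertices \cite{bb}, and B\"or\"oczky and Kov\'acs settled the area--volume problem for six vertices \cite{bk}. Among parallelohedra of given volume the truncated octahedron minimizes the mean width, by L\'angi \cite{langi}, and the surface area, by Hales and Song \cite{hs} and by Cesaroni and Novaga \cite{cn}.

Three of our tools are classical. The cutting planes are those of a power diagram \cite{aurenhammer}. The area of a polygon is a Lorentzian form in its support numbers, a fact that goes back to Minkowski; see \cite{bg}. The linearized closing condition for a spherical polygon is familiar from rigidity theory \cite{gluck}.

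\paragraph{Reading the proofs.}
Section~\ref{sec:cell} treats one cell. Section~\ref{sec:partition} constructs the partition and proves Theorem~\ref{thm:main}. Both rely on Theorem~A, whose proof in Section~\ref{sec:convexity} is independent of them. The corollaries are proved in Section~\ref{sec:consequences}.

\section{Comparison of a vertex cell with a regular cone}\label{sec:cell}

\subsection{The area form}

For $0<\theta<\pi$ put
\[
 \kappa(x,y;\theta)=\frac{2xy-(x^2+y^2)\cos\theta}{2\sin\theta}.
\]
Let $t,t'$ be unit vectors in an oriented plane, with $t'$ obtained by rotating $t$ through $\theta$. Let $Z$ be the point of this plane with $Z\cdot t=x$ and $Z\cdot t'=y$. Then $\kappa$ is the signed area of the quadrilateral with vertices $0,xt,Z,yt'$, and
\begin{equation}\label{eq:dtheta}
 \partial_\theta\kappa=\frac{x^2+y^2-2xy\cos\theta}{2\sin^2\theta}=\frac{|Z|^2}2 .
\end{equation}

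Given $\theta_1,\dots,\theta_r\in(0,\pi)$ with $r\ge2$, read indices cyclically and set
\[
 \mathcal Q(x)=\sum_{j=1}^r\kappa(x_j,x_{j+1};\theta_j),\qquad
 \Theta=\sum_{j=1}^r\theta_j,\qquad \psi_j=\theta_1+\dots+\theta_{j-1}.
\]
We call $\mathcal Q$ the \emph{area form} of these angles. Its partial derivatives are
\begin{equation}\label{eq:grad}
 \partial_j\mathcal Q(x)=\frac{x_{j+1}-x_j\cos\theta_j}{\sin\theta_j}
 +\frac{x_{j-1}-x_j\cos\theta_{j-1}}{\sin\theta_{j-1}} .
\end{equation}
For $\Theta<2\pi$, let $\Gamma$ be the even $\Theta$-periodic function with
\[
 \Gamma(\psi)=\frac{\cos(\psi-\Theta/2)}{2\sin(\Theta/2)}\qquad(0\le\psi\le\Theta).
\]

\begin{lemma}\label{lem:form}
Suppose $\Theta\le2\pi$ and $\mathcal Q(y)>0$. Then
\begin{equation}\label{eq:reverse}
 \mathcal Q(x)\,\mathcal Q(y)\le\bigl(\tfrac12\,x\cdot\nabla\mathcal Q(y)\bigr)^2\qquad(x\in\mathbb R^r).
\end{equation}
If $\Theta<2\pi$, equality holds only for multiples of $y$. In that case, for each $\phi\in\mathbb R^r$, the equation $\nabla\mathcal Q(x)=\phi$ has the unique solution $x_i=\sum_j\Gamma(\psi_i-\psi_j)\phi_j$.
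\end{lemma}

\begin{proof}
Let $h$ be the continuous function on $\mathbb R/\Theta\mathbb Z$ that has $h(\psi_j)=x_j$ and solves $h''+h=0$ between consecutive nodes. Its derivative jumps by \eqref{eq:grad} at $\psi_j$. Integration by parts gives
\begin{equation}\label{eq:wirtinger}
 h''+h=\sum_j\partial_j\mathcal Q(x)\,\delta_{\psi_j},\qquad
 \mathcal Q(x)=\frac12\int_0^\Theta(h^2-h'^2).
\end{equation}
By Wirtinger's inequality, $\mathcal Q\le0$ on the subspace $\{x:\int h=0\}$, which has codimension at most one. If $\Theta<2\pi$, then $\mathcal Q$ is negative definite there.

Write $x=cy+y'$, where $y'$ is $\mathcal Q$-orthogonal to $y$. Then \eqref{eq:reverse} is equivalent to $\mathcal Q(y')\le0$. If $\mathcal Q(y')>0$, the form would be positive definite on the plane spanned by $y$ and $y'$. This is impossible, since that plane meets the above subspace in a nonzero vector. When $\Theta<2\pi$, the same argument excludes $\mathcal Q(y')=0$ unless $y'=0$.

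For $\Theta<2\pi$ the equation $h''+h=0$ has no nonzero $\Theta$-periodic solution, and $\Gamma''+\Gamma=\delta_0$. The last assertion now follows from \eqref{eq:wirtinger}.
\end{proof}

\subsection{Comparing a spherical polygon with a regular one}

By a \emph{spherical polygon} we mean an intersection $N$ of finitely many closed hemispheres of the unit sphere whose area $\omega$ lies in $(0,2\pi)$. Write it without redundant conditions as
\[
 N=\{u:u\cdot t_j\le0,\ j=1,\dots,r\},\qquad |t_j|=1 .
\]
Number the sides counterclockwise. Side $j$ lies on the great circle $t_j^\perp$, runs from the vertex $n_{j-1}$ to the vertex $n_j$, and has length $\phi_j$. The exterior angle $\theta_j$ at $n_j$ is the angle between $t_j$ and $t_{j+1}$. By Gauss--Bonnet, $\Theta=2\pi-\omega$.

If $r=2$, then $N$ is a lune, which we regard as a regular polygon with two sides. If $r\ge3$, the $t_j$ span $\mathbb R^3$, every $\phi_j$ is less than $\pi$, and
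\begin{equation}\label{eq:strict}
 n_i\cdot t_j<0\qquad(i\ne j-1,j).
\end{equation}

Let $\mathcal Q$ be the area form of the exterior angles, and let $x^*$ solve $\nabla\mathcal Q(x^*)=\phi$. Define
\begin{equation}\label{eq:a}
 a(N)=\mathcal Q(x^*)=\frac12\,\phi\cdot x^*
 =\frac12\sum_{i,j}\Gamma(\psi_i-\psi_j)\,\phi_i\phi_j .
\end{equation}
The positivity of this number is part of the next lemma.

\begin{lemma}[The cell comparison]\label{lem:cell}
Let $m\ge3$. If a spherical polygon $N$ has area $\omega$ and at most $m$ sides, then
\[
 a(N)\ge m\,U\Bigl(\frac\pi2-\frac{2\pi-\omega}{2m},\ \frac\pi m\Bigr)>0 .
\]
Equality holds if and only if $N$ is a regular $m$-gon.
\end{lemma}

\begin{proof}
Fix $\omega$, and hence $\Theta$ and $\Gamma$. We evaluate $a$ on regular polygons, show that its minimum is attained, and then prove that every minimizer is regular.

\emph{Step 1: regular polygons.}
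For $r\ge2$ put
\[
 z_r=(\alpha,\beta)=\Bigl(\frac\pi2-\frac\Theta{2r},\ \frac\pi r\Bigr)\in\Delta .
\]
The regular $r$-gon of area $\omega$ has interior angle $2\alpha$. Let $2\delta$ be its side length. The right triangle formed by its center, a vertex and the midpoint of an adjacent side gives $\cos\beta=\cos\delta\sin\alpha$, as in \eqref{eq:profile}. By \eqref{eq:grad}, every coordinate of $x^*$ equals $\delta\tan\alpha$. Thus $a=rU(z_r)$.

If $r<m$, then $z_m=\frac rmz_r+(1-\frac rm)(\frac\pi2,0)$. Hence \eqref{eq:shrink} gives
\begin{equation}\label{eq:fewer}
 mU(z_m)<rU(z_r)\qquad(2\le r<m).
\end{equation}

\emph{Step 2: existence of a minimizer.}
Take a minimizing sequence $N_k$ of polygons with area $\omega$ and at most $m$ sides. Pass to a subsequence on which the number of sides is constant and all $t_j,n_j,\phi_j,\theta_j$ converge. In this step these symbols denote the limits. Put $N=\bigcap_j\{u\cdot t_j\le0\}$. By dominated convergence, $N$ has area $\omega$.

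Choose an interior point of $N$. In polar coordinates about this point, the radial functions of $N_k$ converge uniformly to that of $N$. The limits of the sides with $\phi_j>0$ therefore subdivide $\partial N$ into great-circle arcs, in cyclic order. Let $i,j$ be consecutive indices of such arcs. The exterior angle of $N$ at their junction, which may be zero, is
\[
 \angle(t_i,t_j)\le\theta_i+\dots+\theta_{j-1}.
\]
When summed over all junctions, both sides equal $2\pi-\omega$. So equality holds at each junction.

It follows that the measures $\sum_j\phi_j\delta_{\psi_j}$ of the $N_k$ converge to the corresponding measure of $N$, up to a rotation of $\mathbb R/\Theta\mathbb Z$. Since $\Gamma$ is continuous, \eqref{eq:a} gives $a(N_k)\to a(N)$. Thus $N$ is a minimizer.

\emph{Step 3: the multiplier rule.}
Let $N$ be any minimizer with $r\ge3$ sides, and use the original notation for its data. Carry an orthonormal frame around $\partial N$. Along side $j$ the frame rotates through $\phi_j$ about $-t_j$. At $n_j$ it rotates through $\theta_j$ about $n_j$. A list $(\phi,\theta)\in\mathbb R^{2r}$ describes a closed polygonal curve when the product of these $2r$ rotations is the identity. At $N$ the differential of this product, written as an angular velocity, is
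\begin{equation}\label{eq:closing}
 \sum_j\bigl(n_j\,d\theta_j-t_j\,d\phi_j\bigr).
\end{equation}
The inequalities \eqref{eq:strict} persist under small perturbations, so every nearby closed curve bounds a spherical polygon with $r$ sides. Its area is $\omega$ exactly when $\sum\theta_j=\Theta$.

Because the $t_j$ span $\mathbb R^3$, the three components of \eqref{eq:closing} and the form $\sum d\theta_j$ are linearly independent. Hence there are $w\in\mathbb R^3$ and $c\in\mathbb R$ with
\begin{equation}\label{eq:lagrange}
 da=w\cdot\sum_j\bigl(t_j\,d\phi_j-n_j\,d\theta_j\bigr)+c\sum_jd\theta_j .
\end{equation}
On the other hand, $a$ is the value of $\phi\cdot x-\mathcal Q(x)$ at its critical point $x^*$, which depends smoothly on $(\phi,\theta)$. By \eqref{eq:dtheta},
\[
 da=\sum_jx_j^*\,d\phi_j-\frac12\sum_j|Z_j|^2\,d\theta_j .
\]
Here $Z_j$ is the point of $n_j^\perp=\operatorname{span}(t_j,t_{j+1})$ with $Z_j\cdot t_j=x_j^*$ and $Z_j\cdot t_{j+1}=x_{j+1}^*$.

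The coefficients of $d\phi_j$ give $x_j^*=w\cdot t_j$. So $Z_j$ is the orthogonal projection of $w$ onto $n_j^\perp$. Put $h_j=-w\cdot n_j$, so that $|Z_j|^2=|w|^2-h_j^2$. The coefficients of $d\theta_j$ give $\frac12(h_j^2-|w|^2)=h_j+c$. Therefore
\begin{equation}\label{eq:square}
 (h_j-1)^2\quad\text{does not depend on }j .
\end{equation}

\emph{Step 4: every minimizer is regular.}
Write $\delta_j=\phi_j/2\in(0,\pi/2)$. Let $s_j^\pm$ be the unit vector along the component of $t_{j\pm1}$ orthogonal to $t_j$. Since $x_i^*=w\cdot t_i$, equation \eqref{eq:grad} reads
\[
 2\delta_j=w\cdot(s_j^++s_j^-).
\]
Choose orthonormal coordinates in the plane $t_j^\perp$ with $n_{j-1}=(\cos\delta_j,-\sin\delta_j)$ and $n_j=(\cos\delta_j,\sin\delta_j)$. We have $s_j^+\perp n_j$ and $s_j^-\perp n_{j-1}$, and \eqref{eq:strict} fixes the signs:
\[
 s_j^\pm=(-\sin\delta_j,\pm\cos\delta_j).
\]
Thus $s_j^++s_j^-=-(n_{j-1}+n_j)\tan\delta_j$, and
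\begin{equation}\label{eq:sum}
 h_{j-1}+h_j=2\delta_j\cot\delta_j\in(0,2).
\end{equation}
If $h_{j-1}\ne h_j$, then \eqref{eq:square} gives $h_{j-1}+h_j=2$, contrary to \eqref{eq:sum}. So all the $h_j$ have one positive value, and the vertices of $N$ lie on a circle with axis $w$. The function $\delta\cot\delta$ is strictly decreasing, so \eqref{eq:sum} also shows that all sides have the same length. A convex equilateral polygon inscribed in a circle is regular.

Every minimizer is therefore a regular $r$-gon with $2\le r\le m$, and \eqref{eq:fewer} forces $r=m$.
\end{proof}

\section{Vertex-cell partitions of polyhedra}\label{sec:partition}

\subsection{Weighted vertex cells}

Let $X_1,\dots,X_v$ be the vertices of $P$. Write $j\sim i$ if $X_iX_j$ is an edge, and denote its length and exterior dihedral angle by $\ell_{ij}$ and $\phi_{ij}$. The outer unit normals at $X_i$ form a spherical polygon $N_i$. Its vectors $t_j$ are the directions of the edges leaving $X_i$. Its side lengths are the $\phi_{ij}$, and its exterior angles are the face angles of $P$ at $X_i$. Let $q_i\ge3$ be its number of sides, $\omega_i$ its area and $\mathcal Q_i$ its area form. Then
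\begin{equation}\label{eq:totals}
 \sum_iq_i=2e,\qquad\sum_i\omega_i=4\pi .
\end{equation}

Give each vertex a real weight $g_i$. For $j\sim i$, the plane $|X-X_i|^2-g_i=|X-X_j|^2-g_j$ meets the line $X_iX_j$ at the signed distance
\[
 x_{ij}=\frac{\ell_{ij}^2+g_i-g_j}{2\ell_{ij}}
\]
from $X_i$. These numbers may be negative, and $x_{ij}+x_{ji}=\ell_{ij}$. The \emph{cell} at $X_i$ is the vector $x^{(i)}=(x_{ij})_{j\sim i}$, listed in cyclic order. Its shares of the edge curvature and of the area are
\[
 M_i=\frac12\sum_{j\sim i}\phi_{ij}x_{ij},\qquad S_i=\mathcal Q_i(x^{(i)}).
\]
For all weights, $\sum_iM_i=M$.

\begin{lemma}[Prescribing the edge curvature of the cells]\label{lem:weights}
Given real numbers $\mu_i$ with $\sum\mu_i=M$, there are weights for which $M_i=\mu_i$ for every $i$.
\end{lemma}

\begin{proof}
The equations are
\[
 \sum_{j\sim i}\frac{\phi_{ij}}{\ell_{ij}}(g_i-g_j)=4\mu_i-\sum_{j\sim i}\phi_{ij}\ell_{ij}.
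\]
The left side is the Laplacian of a connected graph with positive edge weights. Its range consists of the vectors with sum zero. The right sides have sum $4M-4M=0$.
\end{proof}

\begin{lemma}[The cells account for the whole area]\label{lem:faces}
For all weights, $S\le\sum_iS_i$.
\end{lemma}

\begin{proof}
Each term of $S_i$ belongs to one face at $X_i$. We show that the terms belonging to a face $F$ have sum at least its area $|F|$.

Work in the plane of $F$, with the origin in that plane, and relabel its vertices as $X_1,\dots,X_m$ in counterclockwise order. Let $\ell_i$ and $u_i$ be the length and the unit direction of $X_{i+1}-X_i$. Put
\[
 C_i=X_i+x_{i,i+1}u_i,\qquad c_i=C_i\cdot u_i .
\]
Then $2\ell_ic_i=|X_{i+1}|^2-|X_i|^2+g_i-g_{i+1}$, so
\begin{equation}\label{eq:telescope}
 \sum_i\ell_ic_i=0 .
\end{equation}

Let $Y_i$ be the point with $Y_i\cdot u_{i-1}=c_{i-1}$ and $Y_i\cdot u_i=c_i$. The term of $S_i$ belonging to $F$ is the signed area of the quadrilateral $X_iC_iY_iC_{i-1}$. The points $Y_i,C_i,Y_{i+1}$ are collinear. Adding the oriented boundaries of the quadrilaterals therefore shows that their signed areas have sum $|F|-A$, where $A$ is the signed area of the closed polygon $Y_1\dots Y_m$.

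Let $\mathcal R$ be the area form of the exterior angles of $F$, which have sum $2\pi$. The point $c_iu_i$ also lies on the line through $Y_i,C_i,Y_{i+1}$. Adding the quadrilaterals with vertices $0,c_{i-1}u_{i-1},Y_i,c_iu_i$ gives $A=\mathcal R(c)$.

Rotate $F$ counterclockwise through a right angle. The new polygon has outer normals $u_i$ and side lengths $\ell_i$. Let $c^0$ be its vector of support numbers. The same decomposition gives $\mathcal R(c^0)=|F|>0$, and \eqref{eq:grad} is the formula for its side lengths, so $\nabla\mathcal R(c^0)=(\ell_i)$. By \eqref{eq:reverse} and \eqref{eq:telescope},
\[
 A\,|F|\le\Bigl(\frac12\sum_i\ell_ic_i\Bigr)^2=0 .
\]
Hence $A\le0$, as required.
\end{proof}

\begin{proposition}[A bound in terms of the angles alone]\label{prop:fan}
Every polyhedron satisfies
\[
 \frac{M^2}S\ge\sum_ia(N_i).
\]
If equality holds, there are weights and a number $\lambda>0$ such that each cell $x^{(i)}$ is $\lambda$ times the vector $x^*$ of $N_i$.
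\end{proposition}

\begin{proof}
By Lemma~\ref{lem:cell}, the numbers $a_i=a(N_i)$ are positive. Put $\lambda=M/\sum a_i$, and use Lemma~\ref{lem:weights} to arrange $M_i=\lambda a_i$. Apply \eqref{eq:reverse} to $\mathcal Q_i$ with $y=x^*$ and $x=x^{(i)}$. This gives $a_iS_i\le M_i^2$. Lemma~\ref{lem:faces} now yields
\[
 S\le\sum_iS_i\le\sum_i\frac{M_i^2}{a_i}=\lambda^2\sum_ia_i=\frac{M^2}{\sum_ia_i}.
\]
In the case of equality, Lemma~\ref{lem:form} shows that each $x^{(i)}$ is a multiple of the corresponding $x^*$. The factor is $M_i/a_i=\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The points
\[
 z_i=\Bigl(\frac\pi2-\frac{2\pi-\omega_i}{2q_i},\ \frac\pi{q_i}\Bigr)
\]
lie in the interior of $\Delta$. By \eqref{eq:totals} and Euler's formula $v-2=e-f$,
\[
 \frac1{2e}\sum_iq_iz_i
 =\Bigl(\frac\pi2-\frac{\pi(v-2)}{2e},\ \frac{\pi v}{2e}\Bigr)
 =\Bigl(\frac\pi p,\frac\pi q\Bigr).
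\]
Proposition~\ref{prop:fan}, Lemma~\ref{lem:cell} and Jensen's inequality give
\[
 \frac{M^2}S\ge\sum_ia(N_i)\ge\sum_iq_iU(z_i)\ge2e\,U\Bigl(\frac\pi p,\frac\pi q\Bigr).
\]
This is \eqref{eq:main}.

Suppose equality holds. Strict convexity gives $z_i=(\pi/p,\pi/q)$ for every $i$, and Lemma~\ref{lem:cell} shows that every $N_i$ is regular. All vertices then have the same degree, all face angles are equal, and all dihedral angles are equal. By Step~1 of that lemma, all coordinates of all the vectors $x^*$ have one value. Proposition~\ref{prop:fan} then shows that all edge lengths $x_{ij}+x_{ji}$ are equal. The faces are thus congruent regular polygons, with the same number at each vertex, and $P$ is a Platonic solid.

Conversely, take a Platonic solid with unit edges. Its exterior dihedral angle is $2\delta$, where $\cos\delta=\cos(\pi/q)/\sin(\pi/p)$. Hence $M=e\delta$ and $S=\frac e2\cot\frac\pi p$, which gives equality.\qed

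\section{Convexity of the profile}\label{sec:convexity}

\begin{proof}[Proof of Theorem A]
Work in the interior of $\Delta$, where $0<\delta<\pi/2$. Put
\[
 \xi=\log\sin\alpha-\log\cos\beta=-\log\cos\delta,\qquad G(\xi)=\delta^2,
\]
so that $U=G(\xi)\tan\alpha$ and $d\delta/d\xi=\cot\delta$. We abbreviate
\[
 T=\tan^2\alpha,\qquad k=\cot^2\delta,\qquad x=\delta\cot\delta,\qquad y=1-x,\qquad W=Tx+ky .
\]
All five numbers are positive. Differentiation and \eqref{eq:profile} give
\[
 G=\frac{x^2}k,\qquad G'=2x,\qquad G''=2ky-2x,\qquad \tan^2\beta=\frac{1+k+T}{kT}.
\]
The first derivatives of $U$ are
\begin{equation}\label{eq:first}
 U_\alpha=(1+T)G+G',\qquad U_\beta=G'\tan\alpha\tan\beta .
\end{equation}
The second derivatives are
\begin{align*}
 U_{\alpha\alpha}&=2\cot\alpha\,\Bigl(\frac{T(1+T)x^2}k+W\Bigr),\\
 U_{\alpha\beta}&=2W\tan\beta,\\
 U_{\beta\beta}&=2\cot\alpha\,\bigl(T+(1+k)y\bigr).
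\end{align*}
The diagonal entries are positive. For the determinant we use the identity
\[
 k\bigl(T+(1+k)y\bigr)-(1+k+T)W=-T(1+T)x .
\]
It gives
\begin{align*}
 \frac{kT}4\bigl(U_{\alpha\alpha}U_{\beta\beta}-U_{\alpha\beta}^2\bigr)
 &=\bigl(T+(1+k)y\bigr)\bigl(T(1+T)x^2+kW\bigr)-(1+k+T)W^2\\
 &=T(1+T)\,x\,\bigl\{x\bigl(T+(1+k)y\bigr)-W\bigr\}\\
 &=T(1+T)\,xy\,\bigl((1+k)x-k\bigr).
\end{align*}
The last factor equals $\cos\delta\,(\delta-\sin\delta\cos\delta)/\sin^3\delta$, which is positive. So the Hessian is positive definite.

For \eqref{eq:shrink}, consider $U(\tau z+(1-\tau)z_0)$ as a function of $\tau$. It is strictly convex on $(0,1)$ and continuous at $1$. It suffices to show that it tends to zero as $\tau\downarrow0$. If $z_0$ is not an endpoint of $H$, then $\delta\to0$ while $\tan\alpha$ stays bounded. If $z_0=(0,\pi/2)$, then $\tan\alpha\to0$. If $z_0=(\pi/2,0)$, we use $\delta\le\beta$ to obtain $U\le\beta^2\tan\alpha=O(\tau)$.
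\end{proof}

\section{Counts, inradius and volume}\label{sec:consequences}

\subsection{Proof of Corollary~\ref{cor:counts}}

We first show that $B$ is strictly decreasing in each variable. Let $2<f\le f'$ and $2<v\le v'$, and put $e=f+v-2$ and $e'=f'+v'-2$. Suppose $e<e'$. Apply \eqref{eq:shrink} with
\[
 z=\frac\pi{2e}(f,v),\qquad z_0=\frac{\pi}{2(e'-e)}(f'-f,\,v'-v)\in H,\qquad\tau=\frac e{e'} .
\]
Since $\tau z+(1-\tau)z_0=\frac\pi{2e'}(f',v')$, we obtain $B(f',v')<B(f,v)$.

Every polyhedron has $f\le2v-4$ and $v\le2f-4$. Theorem~\ref{thm:main} and this monotonicity give the bounds for vertices and for faces. Equality requires a Platonic solid with exactly $n$ vertices and triangular faces, or one with exactly $n$ faces and vertices of degree three.

For the edges, note that $(\pi/p,\pi/q)$ lies on the line $\alpha+\beta=\pi/2+\pi/e$ and that $\pi/q\le\pi/3$. We claim that $U$ is strictly decreasing in $\beta$ along this line for $\beta\le\pi/3$. By convexity it is enough to show that $U_\beta-U_\alpha<0$ at $\beta=\pi/3$.

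At that point put $\rho=\tan\delta$ and $\sigma=\sqrt3\tan\alpha$. From $2\sin\alpha\cos\delta=1$ we get
\[
 \sigma^2=\frac{3(1+\rho^2)}{3-\rho^2},\qquad \sigma^2-1=(1+T)\rho^2 .
\]
Hence \eqref{eq:first} gives
\[
 U_\beta-U_\alpha=\frac{2\delta}\rho(\sigma-1)-(1+T)\delta^2
 =(1+T)\,\delta\,\Bigl(\frac{2\rho}{\sigma+1}-\delta\Bigr).
\]
Since $(3-\rho^2)(1+\frac23\rho^2)^2=3+3\rho^2-\frac49\rho^6$, we have $\sigma\ge1+\frac23\rho^2$. Therefore
\[
 \frac{2\rho}{\sigma+1}\le\frac{3\rho}{3+\rho^2}<\arctan\rho=\delta .
\]
The strict inequality holds because the difference of its two sides vanishes at $\rho=0$ and has derivative $4\rho^4/[(1+\rho^2)(3+\rho^2)^2]$. This proves the claim. For $e\le n$ it follows that
\[
 \frac{M^2}S\ge2e\,U\Bigl(\frac\pi6+\frac\pi e,\frac\pi3\Bigr)
 =B\Bigl(\frac e3+2,\frac{2e}3\Bigr)\ge B\Bigl(\frac n3+2,\frac{2n}3\Bigr).
\]
Equality requires a Platonic solid with $q=3$ and $e=n$. Each solid in the table attains its bound, by Theorem~\ref{thm:main}.\qed

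\subsection{Proofs of Corollaries~\ref{cor:inradius} and~\ref{cor:volume}}

Fejes T\'oth proved that a polyhedron containing a ball of radius $r$ satisfies
\begin{equation}\label{eq:ft}
 S\ge e\,\sin\frac{2\pi}p\,\Bigl(\tan^2\frac\pi p\,\tan^2\frac\pi q-1\Bigr)r^2 ,
\end{equation}
with equality for a Platonic solid and its inscribed ball \cite[Ch.~5]{lagerungen}; see also \cite{ft50,florian}. Multiply \eqref{eq:main} by \eqref{eq:ft}, use $\tan\alpha\sin2\alpha=2\sin^2\alpha$, and take square roots. This gives the inequality of Corollary~\ref{cor:inradius}. Equality there forces equality in \eqref{eq:main}, so $P$ is a Platonic solid. It then forces $r$ to be the inradius.

For Corollary~\ref{cor:volume}, let $V$ be the volume and write
\[
 \frac{M^6}{V^2}=\Bigl(\frac{M^2}S\Bigr)^3\,\frac{S^3}{V^2}.
\]
The cube minimizes $S^3/V^2$ among polyhedra with at most six faces, and the regular dodecahedron minimizes it among those with at most twelve faces \cite{ft48}. The regular octahedron minimizes it among polyhedra with at most six vertices \cite{bk}. By Corollary~\ref{cor:counts}, in each of these classes the same solid is the unique minimizer of $M^2/S$, up to similarity.\qed

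\end{document}
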